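# Dehn functions of Houghton's groups and of Thompson's group $V$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Houghton's group $H_n$ has quadratic Dehn function if and only if $n\ge 6$. The Dehn function of $H_3$ is at least quartic and that of $H_4$ is at least cubic. That of $H_5$ is not quadratic but is at most $N^{\log_2 5}$. The same method bounds the Dehn function of Thompson's group $V$ by $N^2(\log N)^2$, which proves the conjectured quadratic bound up to a logarithmic factor.

## 1. Introduction

Houghton's group $H_n$ consists of the permutations $g$ of $\{1,\dots,n\}\times\mathbb N$ for which there are integers $t_i(g)$ with $(i,m)g=(i,m+t_i(g))$ for all large $m$. It is finitely presented exactly when $n\ge3$ [Br]. Antolín, Burillo and Martino [ABM] solved its conjugacy problem and observed that its word problem can be solved in quadratic time.

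The intrinsic measure of the word problem is the Dehn function $\delta_G(N)$, the largest number of relators needed to fill a null word of length at most $N$. As usual, $f\preceq g$ means $f(N)\le Cg(CN+C)+CN+C$ for some $C$, and $f\simeq g$ means $f\preceq g\preceq f$.

**Previous results.** Lee [Lee] proved exponential upper bounds for Houghton's groups. Douglas and Mghirbi recently obtained $\delta_{H_3}\preceq N^{4+\log_2 107}$, an exponent of about $10.74$ (see [DM, Proposition A.3]). To my knowledge, no Houghton group had a known Dehn function or a known superquadratic lower bound.

Houghton's groups embed in Thompson's group $V$. Thompson's groups $F$ and $T$ have quadratic Dehn function, by Guba [G2] and Migliorini [Mi], and the same is conjectured for $V$ (see [Mi]). Guba [G1] proved $\delta_V\preceq N^{11}$. The best previous bound is $\delta_V\preceq N^6$, due to Lorrain [Lo].

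**Theorem A.** *For $n\geq 3$, the group $H_n$ has quadratic Dehn function if and only if $n\ge6$. More precisely:*

1. $\delta_{H_n}\simeq N^2$ *for all $n\ge 6$;*
2. $\delta_{H_5}\not\preceq N^2$, *but* $\delta_{H_5}\preceq N^{\log_2 5}$;
3. $\delta_{H_4}\succeq N^3$ *and* $\delta_{H_3}\succeq N^4$.

In particular, $\delta_{H_5}$ is not equivalent to $N^d$ for any integer $d$.

**Theorem B.** $N^2\preceq\delta_V\preceq N^2(\log N)^2$.

The quadratic lower bounds are standard, since these groups contain $\mathbb Z^2$ and so are not hyperbolic. We do not determine the exact Dehn functions of $H_3,H_4,H_5$, nor whether the logarithm in Theorem B can be removed.

We also prove that $H_m$ is undistorted in $H_n$ for $3\le m\le n$ (Corollary 5.4). In contrast, $H_2$ is at least quadratically distorted [BCMR].

**Method.** We view words as runs of a machine with $n$ stacks. Three stacks suffice to perform any run in linear time. With six stacks, two such runs can be performed side by side, and this leads to quadratic fillings. With five stacks they cannot, and we turn this into an obstruction.

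Several ingredients have precedents. Lemma 5.3 is in the spirit of Dujmović and Wood's reduction of stack layouts to three stacks [DW]. Chessboard complexes are familiar from the finiteness properties of $H_n$ [Br, Lee]. The numbers $4,3,2$ also occur in Wawrykow's work on configuration spaces of stars [Wa]. Excluding a quadratic Dehn function by differentiating in an asymptotic cone is an idea of Wenger [We].

## 2. Stack machines

A *state* is an $n$-tuple of finite lists, called *stacks*, of distinct *items*. The first entry of a stack is its top. The *move* $g_{ij}$ takes the top item of stack $i$ and puts it on stack $j\neq i$. Its inverse is $g_{ji}$. We use two machines.

* In the *Houghton machine*, moves are the only operations.
* In the *Thompson machine*, items are finite ordered rooted binary trees. Their leaves are labelled by *atoms*, all distinct. Besides moves, one may *split* a top item $(x,y)$ into two items $x,y$ on the same stack, with $x$ on top. The inverse operation is a *merge*.

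In the Houghton machine we also call the items atoms.

States and operations form a graph. A *cell* is a loop of length at most $\ell_0$ in this graph. The *area* of a loop is the least number of conjugates of cells whose product is freely equal to it. The base cases of our inductions concern loops whose lengths are bounded independently of $\ell_0$, and we fix $\ell_0\ge4$ larger than these lengths.

Area is invariant under permuting the stacks. It does not increase if we put further items under the stacks or substitute trees for atoms. Paths of lengths $a,b$ on disjoint sets of stacks commute at cost $ab$.

If the rays of $\{1,\dots,n\}\times \mathbb N$ are viewed as infinite stacks, the $g_{ij}$ become elements of $H_n$. They generate it for $n\geq 3$ (see [ABM]). A null word of length $N$ labels a loop of the Houghton machine, starting with $N$ items on each stack. Every loop is labelled by a null word. So an upper bound on the area of loops is an upper bound on $\delta_{H_n}$.

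In Sections 3–5 we assume $n\ge5$ unless stated otherwise, and put
$$\alpha=2\quad(n\ge6),\qquad \alpha=\log_25\quad(n=5).$$
"Bounded" means bounded independently of the size parameter $N$.

## 3. Pours

A *pour* is a path $g_{ij}^k$. It transfers a block of $k$ items and reverses it. In this section we fill loops made of boundedly many pours.

Let $Y_m$ be the following 2-complex. Its vertices are the arrangements of $m$ labelled, oriented blocks in $n$ stacks. An edge $A_{ij}$ moves a top block $A$ from stack $i$ to stack $j$ and reverses its orientation. There are two kinds of 2-cell:

* *commutation squares*, for two moves on disjoint pairs of stacks;
* *quadrilaterals* $A_{ij}A_{jk}A_{kl}A_{li}$, with $i,j,k,l$ distinct.

The complex $Y_m$ is connected for every $n\ge3$. Indeed, three stacks suffice to sort, and moving a block around three stacks reverses it.

**Lemma 3.1.** *For $n\geq5$, the complex $Y_m$ is simply connected.*

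*Proof.* The complex $Y_0$ is a point. A loop in $Y_1$ is a closed walk of even length in the complete graph on the stacks. Given a subwalk $v_0v_1v_2v_3v_4$, choose $v\notin\{v_0,v_2,v_4\}$. Using quadrilaterals or free reductions, replace both $v_1$ and $v_3$ by $v$. Cancelling the backtrack shortens the loop. This proves the case $m=1$.

Let $m\ge2$ and use induction. An *anchor* $a$ consists of a block, an orientation and a stack. Let $Y(a)\cong Y_{m-1}$ be the subcomplex where that block lies at the bottom of that stack with that orientation. Every edge lies in some $Y(a)$.

Call two anchors adjacent if they have different blocks and different stacks. This defines a graph $\Gamma$. For distinct anchors, $Y(a)\cap Y(a')$ is a copy of $Y_{m-2}$ if they are adjacent, and is empty otherwise. The $Y(a)$ are simply connected and these intersections are connected. Hence a closed walk in $\Gamma$ determines a loop in $Y_m$ up to homotopy, and every loop arises in this way. Triangles of $\Gamma$ give trivial loops, since the corresponding triple intersections are nonempty.

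Fix two blocks $A,B$, and let $\Gamma_0$ be the bipartite graph spanned by their anchors. Suppose a walk passes through $a,c,a'$ with $c\notin\Gamma_0$. The neighbours of $c$ in $\Gamma_0$ span a connected graph, and each of $a,a'$ is adjacent to one of them. So we can push the walk off $c$ across triangles, and eventually into $\Gamma_0$.

Any three $A$-anchors have a common neighbour in $\Gamma_0$. The shortening argument used for $m=1$ therefore reduces us to 4-cycles $a,b,a',b'$ in $\Gamma_0$.

If $m\ge3$, such a cycle is coned off by an anchor of a third block on a fifth stack. If $m=2$, at least three stacks are not used by $b,b'$, and we can pass from $a$ to $a'$ by moves of $A$ among these stacks. Subdividing the cycle, we may thus assume that $a,a'$ differ by one move. In the same way we may then assume that $b,b'$ differ by one move. The corresponding loop is a commutation square. ∎

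Let $\Lambda(k)$ be the area of the loop $g_{12}^kg_{23}^kg_{34}^kg_{41}^k$ on $k$ items.

**Lemma 3.2.** $\Lambda(k)=O(k^\alpha)$.

*Proof for $n=5$.* Cut the items into a top block $A$ and a bottom block $C$, of sizes $a=\lfloor k/2\rfloor$ and $c=\lceil k/2\rceil$. Up to a cyclic shift, the loop is
$$(C_{12}C_{23})(A_{23}A_{34})(C_{34}C_{41})(A_{41}A_{12}).$$
Two $C$-quadrilaterals turn it into $C_{15}C_{53}(A_{23}A_{34})C_{35}C_{51}(A_{41}A_{12})$.

One $A$-quadrilateral replaces $A_{23}A_{34}$ by $A_{21}A_{14}$. This commutes with $C_{53}$, which then cancels. A second one restores $A_{23}A_{34}$. This commutes with $C_{15}$, which also cancels. What remains is a third $A$-quadrilateral. Thus $\Lambda(k)\le3\Lambda(a)+2\Lambda(c)+4ac$, which gives the claim.

*Proof for $n\ge6$.* Cut the items into blocks $A,B,C$, from the top, of sizes $a,b,a$. Up to a cyclic shift, the loop is
$$B_{12}(C_{12}C_{23})B_{23}(A_{23}A_{34})B_{34}(C_{34}C_{41})B_{41}(A_{41}A_{12}).$$
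At cost $4\Lambda(a)$ it becomes
$$B_{12}(C_{15}C_{53})B_{23}(A_{26}A_{64})B_{34}(C_{35}C_{51})B_{41}(A_{46}A_{62}).\tag{1}$$
Erasing $B$ leaves the boundary of a $2\times2$ grid of commutation squares in $Y_2$. We build a subcomplex of $Y_3$ over this grid.

* Over each vertex, put $B$ on top of any stack with either orientation. This gives a copy of the simply connected complex $Y_1$.
* Over each edge, take all lifts in which $B$ is on top of a stack not used by the edge. There are at least three such stacks, so any two lifts are joined by a strip of commutation squares. Include these squares.
* Over each square, take a lift with $B$ on top of a fifth stack.

This subcomplex is simply connected and contains the loop (1). It has no $A$- or $C$-quadrilaterals. Hence there is an absolute constant $M\ge1$ such that
$$\Lambda(k)\le4\Lambda(a)+M\Lambda(b)+Mk^2.$$

Put $\varepsilon=1/(4M+1)$ and $a=\lfloor(1-\varepsilon)k/2\rfloor$. For $k\ge2/\varepsilon$ we have $b\le2\varepsilon k$, so
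$$4a^2+Mb^2\le\big((1-\varepsilon)^2+4M\varepsilon^2\big)k^2=(1-\varepsilon)k^2.$$
Induction gives $\Lambda(k)\le (M/\varepsilon)k^2$. ∎

**Proposition 3.3.** *A loop consisting of boundedly many pours on $O(N)$ items has area $O(N^\alpha)$.*

*Proof.* Initially regard each nonempty stack as one block. Each pour cuts at most one block in two. Using the final subdivision throughout, we obtain a path of bounded length in $Y_m$, with $m$ bounded.

This path is closed, except that blocks of size one may end up formally reversed. We correct each of these with one cell, replacing one of its moves $g_{ij}$ by $g_{il}g_{lj}$.

Only finitely many loops in the complexes $Y_m$ can occur. By Lemma 3.1, boundedly many 2-cells fill each of them. A commutation square costs $O(N^2)$, and a quadrilateral costs $O(N^\alpha)$ by Lemma 3.2. ∎

## 4. Routines

This section applies to both machines. All paths have length $O(N)$ and all states have $O(N)$ items.

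A *connector* is a path consisting of boundedly many pours. Two states are *close* if a connector joins them. By the proof of Proposition 3.3 and the connectedness of $Y_m$, this means that one is obtained from the other by cutting into boundedly many blocks, then rearranging and reversing blocks. It follows that:

* closeness is preserved by deleting the same items from both states;
* closeness is preserved by placing close states on top of close states;
* close states supported on the same three or more stacks are joined by a connector using only those stacks.

For each pair of states with the same items, fix a path between them with as few pours as possible.

Suppose paths $p,q$ have close initial states and close final states. Let $d(p,q)$ be the area of the loop formed by $p$, $q$ and the two fixed connectors. Write $p\approx q$ if $d(p,q)=O(N^\alpha)$. Proposition 3.3 gives the following, each up to an additive error $O(N^\alpha)$:

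* $d$ is independent of the choice of connectors, and is unchanged by adding connectors at the ends of $p$ or $q$;
* $d$ satisfies the triangle inequality and is subadditive under concatenation;
* $d$ does not increase when the same state is put underneath both paths.

A *routine* is a path all of whose states are supported on stacks $1,2,3$. A *placement* of a routine runs it on any three distinct stacks, on top of a fixed state on other atoms, called the *background*.

An item is *idle* in a path if no operation touches it. Idle items lie at the bottoms of the stacks. Deleting them from a routine gives its *core*, of which the routine is a placement. A core of length $k$ has $O(k)$ items in each state.

**Lemma 4.1 (transport).** *If $p,p'$ are placements of the same routine with close initial states, then $p\approx p'$.*

*Proof.* Let $R(k)$ be the supremum of $d(p,p')$ over pairs of placements, with empty backgrounds, of a core of length at most $k$.

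Consider two placements of such a core, with $k=O(N)$, whose backgrounds differ by a bounded number $b$ of pours. We claim that
$$d(p,p')\le(b+1)R(k)+O(N^\alpha).\tag{2}$$
Before each background pour, from stack $i$ to stack $j$ say, relocate the core to three stacks other than $i,j$. This is possible because $n\geq5$, and it costs $R(k)+O(N^\alpha)$. The pour now commutes with the placement at cost $O(N^2)$. One last relocation gives $p'$. This proves (2).

Now take two placements with empty backgrounds of a core of length at most $N$. Cut it into $K$ pieces of length at most $\lceil N/K\rceil$. The core of each piece appears in two placements, whose backgrounds consist of the same three lists on possibly different stacks. These backgrounds differ by at most $b_0$ pours, where $b_0$ is independent of both $K$ and $N$. By (2),
$$R(N)\le K(b_0+1)R(\lceil N/K\rceil)+O_K(N^\alpha).$$
Take $K=2(b_0+1)$. The coefficient is then $K^2/2<K^\alpha$, so $R(N)=O(N^\alpha)$.

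For the general statement, pass to the core. The two backgrounds are close, so (2) applies. ∎

Given an initial state and boundedly many routines, define a path
$$[w_1,\dots,w_r]$$
as follows. Delete the initial items of $w_1$ from the current state to obtain a background. Follow the fixed path of pours to the placement of $w_1$ on stacks $1,2,3$ over that background, and run $w_1$. Continue with $w_2$, and so on. We use this notation only when the numbers of pours are bounded.

By Lemma 4.1, *any* path that starts close to the given state and consists of placements of $w_1,\dots,w_r$ separated by connectors is $\approx[w_1,\dots,w_r]$. In particular, we may cut an entry into two consecutive pieces, or replace it by its core.

**Lemma 4.2 (interchange).** *If the routines $v,w$ have disjoint sets of atoms, then $[v,w]\approx[w,v]$.*

*Proof.* By the properties of closeness, the initial state is close to one with three layers: the initial state of $v$, that of $w$, and a common background. Any interleaving of boundedly many consecutive pieces of $v$ and of $w$ can be run from there using connectors.

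If $n\ge6$, place $v$ on stacks $1,2,3$ and $w$ on stacks $4,5,6$. They commute at cost $O(N^2)$.

If $n=5$, let $Q(N)$ be the worst cost for two cores of length at most $N$ with no further items. Halve both routines and make four interchanges. By Lemma 4.1,
$$Q(N)\le4Q(\lceil N/2\rceil)+O(N^\alpha).$$
Since $2^\alpha=5$, this gives $Q(N)=O(N^\alpha)$. ∎

## 5. Upper bounds for Houghton's groups

We work in the Houghton machine. We first fill closed routines, and then reduce arbitrary loops to these.

Colour the items red and blue. For a routine $w$, let $w_r$ and $w_b$ be the routines obtained by keeping only the red or only the blue items. Their lengths add up to $|w|$.

For a list $s$, let $U(s)$ be the routine that starts at $(s,\emptyset,\emptyset)$ and deals the items one at a time, red to stack 2 and blue to stack 3. For a state $\sigma=(s_1,s_2,s_3)$, let $U(\sigma)$ stand for the sequence $U(s_1),U(s_2),U(s_3)$.

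**Lemma 5.1 (separation).** *If $w$ is a routine from $\sigma$ to $\tau$ of length at most $N$, with $O(N)$ items, then*
$$[w,U(\tau)]\approx[U(\sigma),w_r,w_b].$$

*Proof.* Both paths start at $\sigma$. Both end close to a state made of the red and blue sublists of the three stacks of $\tau$. Let $S(k)$ be the worst distance between them for cores of length at most $k$.

Suppose $w$ has core $\bar w:\bar\sigma\to\bar\tau$ and idle part $\rho$. The routine $U(ss')$ is a placement of $U(s)$ followed by a placement of $U(s')$. So transport and interchange give
$$[w,U(\tau)]\approx[\bar w,U(\bar\tau),U(\rho)],\qquad [U(\sigma),w_r,w_b]\approx[U(\bar\sigma),\bar w_r,\bar w_b,U(\rho)].$$
The distance for $w$ is therefore at most $S(|w|)+O(N^\alpha)$.

Now cut a core $w$ into halves $w'w''$, with middle state $\mu$. Apply the preceding estimate twice:
$$[w',w'',U(\tau)]\ \to\ [w',U(\mu),w''_r,w''_b]\ \to\ [U(\sigma),w'_r,w'_b,w''_r,w''_b].$$
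Finally interchange $w'_b$ and $w''_r$. This gives $S(N)\le2S(\lceil N/2\rceil)+O(N^\alpha)$, so $S(N)=O(N^\alpha)$. ∎

**Proposition 5.2.** *A closed routine $w$ of length $N$ has area $O(N^\alpha)$.*

*Proof.* Delete the idle items. For any colouring, $w_r$ and $w_b$ are closed. Let $u=[U(\sigma)]$, where $\sigma$ is the base state of $w$. Lemma 5.1 compares $wu$ with $u$ followed by conjugates of placements of $w_r$ and $w_b$. Hence
$$\operatorname{Area}(w)\le\operatorname{Area}(w_r)+\operatorname{Area}(w_b)+O(N^\alpha).$$

If no item makes more than $N/3$ moves, we can colour so that $|w_r|,|w_b|\le2N/3$. Then $|w_r|^\alpha+|w_b|^\alpha\le\frac23N^\alpha$.

Otherwise, colour red just one item that makes more than $N/3$ moves. Then $w_r$ is a one-item loop, which is filled by at most $N$ triangles, and $|w_b|\le 2N/3$. In both cases induction on $N$ gives the bound. ∎

**Lemma 5.3 (three stacks suffice).** *Let $n\ge3$, and let $p$ be a path from $\sigma$ to $\tau$ of length $N$, with $O(N)$ items. There is a routine of length $O(N)$ whose initial state is close to $\sigma$ and whose final state is close to $\tau$.*

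*Proof.* Let $s$ be a list at the top of stack 1. Each of the following takes $O(|s|)$ moves on three stacks and disturbs no other item.

(a) We can separate $s$ into boundedly many prescribed subsequences, in any order. For two subsequences, deal to stacks 2 and 3 and pour back; for more, repeat. In reverse, we can merge boundedly many lists in any prescribed way.

(b) We can pass $s$ through one stack. Push its items in order onto stack 2, pop them to stack 3 according to any valid schedule, and pour back. The result lists the items in the order in which they were popped.

Precede $p$ by building $\sigma$ stack by stack, and follow it by dismantling $\tau$ stack by stack. Each item then has a sequence of *events*, numbered from 0: its insertion, its moves, and its removal.

Let $s_t$ list the items that have an event numbered $t$, in the order of those events. Let $r_t$ list the same items in order of removal. Then $\sum_t|s_t|=O(N)$. Also $(s_0,\emptyset,\emptyset)$ is close to $\sigma$, and $(r_0,\emptyset,\emptyset)$ is close to $\tau$.

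We convert $s_t$ into $r_t$ recursively.

1. Separate $s_t$ as $s^+s^-$, where $s^-$ contains the items whose event $t$ is their removal.
2. Separate $s^+$ according to the stack on which event $t$ puts the item.
3. The items of one part enter a common stack at their event $t$ and leave it at their event $t+1$. So (b) sorts this part by the time of event $t+1$. Do this for each part, using (a) to bring it to the top.
4. Merge the parts to obtain $s_{t+1}$, and recursively convert it into $r_{t+1}$ on top of $s^-$.
5. Merge $r_{t+1}$ with $s^-$ to obtain $r_t$.

The total number of moves is $O(\sum_t|s_t|)=O(N)$. ∎

**Corollary 5.4.** *For $3\le m\le n$, the subgroup $H_m$ is undistorted in $H_n$.*

*Proof.* Let $g\in H_m$ have length $N$ in $H_n$. Run a shortest word for $g$ with $N$ items on each stack. Delete the items that start on stacks $m+1,\dots,n$. Since $g$ fixes those rays, the endpoints of the resulting path are supported on the first $m$ stacks. Lemma 5.3 and two connectors on these stacks give a word of length $O(N)$ for $g$ in $H_m$. ∎

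**Proof of the upper bounds in Theorem A.** For a path $p$, define a shortcut $\tilde p$ with the same endpoints: delete the idle items, apply Lemma 5.3, add connectors at both ends, and restore the idle items. If $|p|=1$, take $\tilde p=p$. If $p$ is closed, take $\tilde p$ trivial.

Let $p=p'p''$ and consider the loop $\tilde p'\tilde p''\tilde p^{-1}$. After deleting the idle items of $p$, it has $O(|p|)$ items. It consists of connectors and at most three placements of routines of length $O(|p|)$.

By Lemma 4.1 we may move these placements, together with their backgrounds, to stacks $1,2,3$. We can then take all the connectors on those stacks as well. The result is a closed routine of length $O(|p|)$. By Proposition 5.2, the loop $\tilde p'\tilde p''\tilde p^{-1}$ has area $O(|p|^\alpha)$.

Repeatedly halving a loop of length $N$ now bounds its area by
$$\sum_{j\geq0}2^j\,O\big((N/2^j)^\alpha\big)=O(N^\alpha).\qquad∎$$

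## 6. Thompson's group $V$

We use the Thompson machine with $n=6$, so $\alpha=2$. Loops consisting only of moves have quadratic area, by Section 5.

For a list $s$ of trees, let $E(s)$ be the following routine. Start at $(s,\emptyset,\emptyset)$. If the top item of stack 1 is an atom, move it to stack 2, and otherwise split it. Repeat until stack 1 is empty. The length of $E(s)$ is at most twice the number of atoms. Also, $E(ss')$ is a placement of $E(s)$ followed by a placement of $E(s')$.

For a three-stack state $\sigma$, define $E(\sigma)$ as we defined $U(\sigma)$. It ends close to the state $\sigma^\flat$ obtained by replacing each tree by its list of atoms.

Let $\pi:\sigma\to\tau$ be a routine consisting of moves. Define $\pi^\flat:\sigma^\flat\to\tau^\flat$ by replacing each move $g_{ij}$ of a tree with $k$ atoms by $g_{il}^kg_{lj}^k$, where $\{i,j,l\}=\{1,2,3\}$.

**Lemma 6.1.** *If $\pi$ has $O(N)$ atoms and $|\pi^\flat|\le N$, then $[\pi,E(\tau)]\approx[E(\sigma),\pi^\flat]$.*

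*Proof.* Let $C(k)$ be the worst distance for cores with $|\pi^\flat|\le k$. Such a core has at most $k$ atoms. Exactly as in Lemma 5.1, idle items add only $O(N^2)$ to the distance.

For the core of a single move of a tree $x$, both sides consist of one placement of $E(x)$ and connectors. Lemma 4.1 gives the bound $O(N^2)$ in this case.

In general, write $\pi=\pi'g\pi''$, where $g$ is a single move and $|\pi'^\flat|,|\pi''^\flat|\le N/2$. Treating the three pieces in turn gives $C(N)\le2C(\lfloor N/2\rfloor)+O(N^2)$. ∎

Suppose the trees of $s$ are built from a set $Z$ of disjoint subtrees. Let $E_Z(s)$ be defined like $E(s)$, but treating the members of $Z$ as atoms. Let $s^Z$ be the list of these members, in order.

**Lemma 6.2.** *If $s$ has $O(N)$ atoms, then $[E(s)]\approx[E_Z(s),E(s^Z)]$.*

*Proof.* The routine $E(s)$ is obtained from $E_Z(s)$ by replacing the move of each $z\in Z$ by a placement of $E(z)$. For a subpath $v$ of $E_Z(s)$, let $\hat v$ be the corresponding subpath of $E(s)$, and let $o(v)$ list the items that $v$ moves. Pass to cores. We show that $[\hat v]$ and $[v,E(o(v))]$ are at distance $O(k^2)$ whenever $|\hat v|\le k$. Let $B(k)$ be the worst such distance.

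If $v$ is a single split, the two paths agree. If it is a single move, Lemma 4.1 gives the bound.

In general, write $v=v'gv''$, where $g$ is a single operation and $|\hat v'|,|\hat v''|\le k/2$. At cost $2B(\lfloor k/2\rfloor)+O(k^2)$, we replace $[\hat v]$ by
$$[v',E(o(v')),\,g,E(o(g)),\,v'',E(o(v''))].$$
The routine $E_Z(s)$ never touches an item again after moving it. So interchange lets us move the three expansions to the end, where they combine to $E(o(v))$. Thus $B(k)\le2B(\lfloor k/2\rfloor)+O(k^2)$, as required. ∎

Any two three-stack states on the same $m$ items are joined by a routine of moves in which *each item* moves $O(\log (m+1))$ times. Collect the items on stack 1, perform a binary radix sort using (a) of Lemma 5.3, and distribute them. Fix one such *sorting routine* for each pair of states.

**Proposition 6.3.** *Let $w:\sigma\to\tau$ be a routine of length at most $N$ with at most $3N$ atoms. Let $\pi$ be the sorting routine from $\sigma^\flat$ to $\tau^\flat$. Then*
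$$d\big([w,E(\tau)],[E(\sigma),\pi]\big)=O(N^2\log^2(N+1)).$$

*Proof.* Let $P(N)$ be the worst distance, and let $N\geq2$. We use the earlier lemmas with size parameter $N\log N$, so that $\approx$ now means cost $O(N^2\log^2N)$.

Let $v:\sigma_1\to\tau_1$ be one half of $w$, with core $\bar v:\bar\sigma\to\bar\tau$ and idle part $\rho$. Start with $Z$ equal to the set of items of $\bar\sigma$. Each time $\bar v$ splits a member of $Z$, replace that member by its two children. At the end, $|Z|\le3|v|$ and every item occurring in $\bar v$ is built from $Z$. So $\bar v$ is a routine with the members of $Z$ as atoms.

Let $\pi_v$ be the sorting routine from $\bar\sigma^Z$ to $\bar\tau^Z$. It moves each member of $Z$ only $O(\log N)$ times, so $|\pi_v^\flat|=O(N\log N)$. We have
$$\begin{aligned}
[v,E(\tau_1)]&\approx[\bar v,E_Z(\bar\tau),E(\bar\tau^Z),E(\rho)]\\
&\to[E_Z(\bar\sigma),\pi_v,E(\bar\tau^Z),E(\rho)]\\
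&\approx[E_Z(\bar\sigma),E(\bar\sigma^Z),\pi_v^\flat,E(\rho)]\\
&\approx[E(\sigma_1),\pi_v^\flat].
\end{aligned}$$
The first and last steps use Lemma 6.2 and interchange. The third uses Lemma 6.1. The second costs at most $P(\lceil N/2\rceil)+O(N^2\log^2N)$.

Applying this to both halves $w',w''$ transforms $[w,E(\tau)]$ into $[E(\sigma),\pi_{w'}^\flat,\pi_{w''}^\flat]$. This differs from $[E(\sigma),\pi]$ by a loop of moves of length $O(N\log N)$, which Section 5 fills. Hence
$$P(N)\le2P(\lceil N/2\rceil)+O(N^2\log^2N),$$
and the proposition follows. ∎

If $w$ is closed, then $\pi$ is a loop of moves of length $O(N\log N)$. So a closed routine of length $O(N)$ with $O(N)$ atoms has area $O(N^2\log^2N)$.

**Proof of Theorem B.** Two trees $T,T'$ on the same atoms determine an element $\langle T,T'\rangle\in V$, namely the tree pair that matches equal atoms [CFP]. Every element arises in this way. Substituting trees for atoms does not change the element, and $\langle T,T'\rangle\langle T',T''\rangle=\langle T,T''\rangle$.

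Encode a list $x_1,\dots,x_k$ as the tree $(x_1,(x_2,(\dots,x_k)))$. Encode a nonempty state $\sigma$ as a tree $T(\sigma)$ by encoding each nonempty stack and then encoding the list of results. An operation $\sigma\to\tau$ leaves the untouched part of each stack intact as a subtree. So the elements $\langle T(\sigma),T(\tau)\rangle$ lie in a fixed finite subset of $V$.

Take a finite presentation of $V$ whose generators include this subset. Paths of the machine then give words, and cells give null words of bounded length.

For each generator and its inverse, fix a tree pair. Fix also a routine leading from the first tree, alone on stack 1, to the second, obtained by splitting, sorting and merging.

Let $a_1\cdots a_N$ be a null word. There are trees $T_0,\dots,T_N$ on a common set of $O(N)$ atoms such that $(T_{k-1},T_k)$ is obtained from the pair for $a_k$ by substitution. This is because applying each successive generator requires subdividing only boundedly many leaves. Since the word is null, $T_N=T_0$.

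The corresponding routines concatenate to a closed routine of length $O(N)$ with $O(N)$ atoms, which has area $O(N^2\log^2N)$. Its word is obtained from $a_1\cdots a_N$ by replacing each letter by a bounded word for the same element. So $a_1\cdots a_N$ has area $O(N^2\log^2N)$ in $V$. ∎

## 7. Three and four rays

Let $(n,h)=(3,4)$ or $(4,3)$. We prove that $\delta_{H_n}\succeq N^h$.

Let $\mathcal G$ be the graph of the Houghton machine on a set $S$ of $h$ items. Let $\Delta$ be the *chessboard complex*. Its vertices are the pairs (item, stack), and its simplices are the sets of pairs with distinct items and distinct stacks.

In both cases $\Delta$ is connected, with 12 vertices, 36 edges and 24 triangles, and every vertex link is a hexagon. So $\Delta$ is a closed surface of Euler characteristic 0, and $\pi_1\Delta$ has an element of infinite order.

The bottom items of the nonempty stacks of a state $\sigma$ define a simplex $b(\sigma)$ of $\Delta$. If some item does not move along a path, then the bottom item of its stack does not change. In that case all the simplices $b(\sigma)$ along the path share a vertex.

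Define $\beta:\mathcal G\to\Delta$ by sending $\sigma$ to the barycentre of $b(\sigma)$. Send an edge $\sigma\tau$ to the two segments through the barycentre of the nonempty face $b(\sigma)\cap b(\tau)$. This map has two properties.

1. *A loop in which some item does not move has null-homotopic image.* Its image lies in the star of a vertex.
2. *$\beta$ is surjective on fundamental groups.* Given an edge loop $(v_r)$ in $\Delta$, choose states $\sigma_r$ with $v_r,v_{r+1}\in b(\sigma_r)$. Join $\sigma_{r-1}$ to $\sigma_r$ without moving the item of $v_r$, which is possible because $n\ge3$. The image of this path stays in the star of $v_r$. So the resulting loop maps to a loop homotopic to the given one.

Choose a loop $\gamma$ in $\mathcal G$ whose image has infinite order. In $\gamma^2$, replace each item by a block of $k$ items and each move $g_{ij}$ by $g_{ij}^k$. Each block is reversed an even number of times, so the result is a loop. It is labelled by a null word $w_k$ of length $O(k)$.

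Fix a finite presentation of $H_n$ on the $g_{ij}$, $i<j$, with relators of length at most $\ell$. Suppose $w_k$ is freely equal to a product of $A$ conjugates of relators. Put enough extra items under the stacks for this product to be run as a path.

Choose one item from each block, and delete all other items. This induces a homomorphism to $\pi_1\mathcal G$ that sends our loop to $\gamma^2$. Since $\beta(\gamma^2)$ is nontrivial, property 1 shows that one of the $A$ relator loops moves all $h$ chosen items.

There are $k^h$ choices. A relator loop moves at most $\ell$ items, so it accounts for at most $\ell^h$ choices. Hence $A\ge(k/\ell)^h$. This proves Theorem A(3). ∎

## 8. Five rays

It remains to prove that $\delta_{H_5}$ is not quadratic. Let $\mathbb D$ be the unit disc. We use the following result.

**Theorem** (Lytchak, Wenger and Young [LWY, §1.2 and Corollary 1.9]). *Let $\mathcal C$ be an asymptotic cone of a finitely presented group with at most quadratic Dehn function. Then every Lipschitz loop in $\mathcal C$ is the trace of a Sobolev map $\varphi\in W^{1,2}(\mathbb D,\mathcal C)$.*

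### Functions on the cone

Let $\mathcal C$ be an ultralimit of $H_5$ with its word metric divided by $N$, based at the identity. The functions $t_i/N$ induce 1-Lipschitz functions $h_i:\mathcal C\to\mathbb R$.

Let $\Sigma$ be the union of five rays with common origin $o$. Identify $(i,m)$ with the point at distance $m+\frac12$ from $o$ on ray $i$. Write $|y|$ for the distance from $y\in\Sigma$ to $o$. Below, "in ray $i$" excludes the origin.

Let $\Omega$ be the ultraproduct of the sets $\{0,\dots,N-1\}$, with its Loeb probability measure $\mu$. This is the countably additive extension of the ultralimit of normalized counting measure. For $s=(s_N)\in\Omega$ and $q=(g_N)\in\mathcal C$, define
$$p_s(q)=\lim \tfrac1N\big((1,2s_N)g_N\big),\qquad p'_s(q)=\lim \tfrac1N\big((1,2s_N+1)g_N\big).$$
These 1-Lipschitz maps $\mathcal C\to\Sigma$ track two initially adjacent items. The following properties hold for both $p_s$ and $p'_s$.

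**(P)** Along a curve on which $p_s$ stays in ray $i$, the function $|p_s|-h_i$ is constant. Indeed, while an item stays in stack $i$, its depth changes exactly as $t_i$ does, so this function is locally constant.

**(D)** For fixed $q$, the image of $\mu$ under $s\mapsto p_s(q)$ is bounded above by length measure on $\Sigma$. This holds because distinct items occupy distinct positions.

Define
$$F(q)=\mu\{s: p_s(q)\ne p'_s(q)\}.$$
Suppose $q,q'$ are at distance $r$. If $p_s(q)$ and $p_s'(q)$ are both farther than $r$ from $o$, then by (P) they coincide at $q$ exactly when they coincide at $q'$. By (D), $F$ is therefore 10-Lipschitz. Define $G$ in the same way, using pairs that start on ray 4.

Consider the words
$$v_N=(g_{12}g_{13})^Ng_{31}^N,\qquad w_N=(g_{45}g_{43})^Ng_{34}^N.$$
The first represents an element supported on rays 1 and 2, and it separates every pair counted by $F$. The second does the same for $G$ on rays 4 and 5. These elements commute, so the commutators define a Lipschitz loop $c$ in $\mathcal C$.

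On the four successive sides of $c$ we have $G=0$, $F=1$, $G=1$ and $F=0$. Thus $\oint_cF\,dG=1$.

Suppose $\delta_{H_5}\preceq N^2$, and let $\varphi$ be a Sobolev filling of $c$. The integral of the Jacobian of a $W^{1,2}$ map to $\mathbb R^2$ depends only on its trace, so
$$\int_{\mathbb D}\det\big(\nabla(F\circ\varphi),\nabla(G\circ\varphi)\big)=1.\tag{3}$$
We show that the integrand vanishes almost everywhere.

### The gradient estimate

Put $\xi_i=\nabla(h_i\circ\varphi)$. Call a curve in $\mathbb D$ *good* if $\varphi$ is absolutely continuous on it, and the derivatives of $h_i\circ\varphi$, $F\circ\varphi$ and $G\circ\varphi$ along it are given almost everywhere by their gradients. We choose a representative of $\varphi$ for which all curves outside a family of 2-modulus zero are good [HKST, Chapter 7]. In particular, almost every segment in a given direction is good, and so is almost every small circle about any given point.

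Let $I(z)$ be the set of indices $i$ such that $\xi_i(z)\neq0$ and at least two other $\xi_j(z)$ are nonzero multiples of $\xi_i(z)$. *Since there are only five indices, the vectors $\xi_i(z)$ with $i\in I(z)$ are all parallel.*

**Lemma 8.1.** *For each unit vector $e$ and almost every $z\in\mathbb D$,*
$$|\nabla(F\circ\varphi)(z)\cdot e|\le\sum_{i\in I(z)}|\xi_i(z)\cdot e|.$$
*The same holds for $G$.*

*Proof.* Consider a compact good segment $z(t)=z_0+te$. Put $\eta_i(t)=h_i(\varphi(z(t)))$, and write $p_s(t)$ for $p_s(\varphi(z(t)))$. Call $t$ *regular* if $z(t)$ is a Lebesgue point of every $\xi_i$ and $\eta_i'(t)=\xi_i(z(t))\cdot e$ for every $i$. By Fubini's theorem, we may assume that almost every $t$ is regular.

*Step 1: for almost every $s$, the path $p_s(t)$ visits $o$ finitely often.* Partition the segment into intervals $J$. By (D), the set of $s$ that visit $o$ during $J$ lies in a set of measure at most five times the length of $\varphi\circ z|_J$. Sum over $J$, let the mesh tend to zero, and apply Fatou's lemma.

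*Step 2: let $E$ be a measurable set of times. The set of $s$ for which $p_s$ passes from $o$ into ray $i$ at a time in $E$ has outer measure at most $\int_E|\eta_i'|$.*

First consider only those $s$ that then stay in ray $i$ for time at least $\varepsilon$. Partition the segment into half-open intervals $J$ shorter than $\varepsilon$, with excluded right endpoints $t_J$. If $p_s$ enters at time $t\in E\cap J$, then (P) gives $|p_s(t_J)|=\eta_i(t_J)-\eta_i(t)$. By (D), the outer measure of these $s$ is at most the length of $\eta_i(E\cap J)$, which is at most $\int_{E\cap J}|\eta_i'|$. Sum over $J$ and let $\varepsilon\to0$.

The same estimate holds for arrivals at $o$, and Steps 1 and 2 also hold for $p'_s$. So for almost every $s$, each visit of $p_s$ or $p_s'$ to $o$ occurs at a regular interior time $t$. Moreover, the item arrives along a ray $i$ with $\eta_i'(t)<0$ and leaves along a ray $j$ with $\eta_j'(t)>0$. In particular, $i\ne j$.

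*Step 3: at such a visit, $\xi_j(z)$ is a negative multiple of $\xi_i(z)$, where $z=z(t)$.*

Since $z$ is a Lebesgue point, there are radii $r\to0$ such that the circle of radius $r$ about $z$ is good and the integral of each $|\xi_k-\xi_k(z)|$ over it is $o(r)$. Uniformly in unit vectors $\theta$, we then have
$$h_j(\varphi(z+r\theta))-h_j(\varphi(z))=r\,\xi_j(z)\cdot\theta+o(r).\tag{4}$$
Indeed, this holds for $\theta=e$ by regularity, and extends to all $\theta$ by integrating around the circle.

At $z+re$, the item is in ray $j$, and its distance from $o$ is the left side of (4). By (P), it stays in ray $j$ along the circle as long as that quantity stays positive. Hence, if $\xi_j(z)\cdot\theta>0$, the item is in ray $j$ at $z+r\theta$ for all sufficiently small radii in our sequence.

Starting from $z-re$, the same argument puts it in ray $i$ whenever $\xi_i(z)\cdot\theta>0$. These two open half-circles of directions must therefore be disjoint. This proves Step 3.

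*Step 4: conclusion.* Take $s$ outside the null sets above. Suppose $p_s$ and $p'_s$ coincide at exactly one end of the segment. By (P), whether they coincide can change only when one of them visits $o$. So there is a time $t$ at which both are at $o$, such that they coincide just on one side of $t$ and differ just on the other.

On the side where they differ, they lie in different rays, again by (P). Neither is the ray they share on the other side, because no item leaves along the ray by which it arrived. By Step 3, these three rays have parallel nonzero gradients, so all three belong to $I(z(t))$. In particular, $p_s$ enters a ray belonging to $I(z(t))$ at time $t$.

By Step 2, the values of $F\circ\varphi$ at the two ends of the segment differ by at most
$$\int\sum_{i\in I(z(t))}|\eta_i'(t)|\,dt.$$
Apply this to all subsegments and differentiate. The proof for $G$ is identical. ∎

Apply Lemma 8.1 to a countable dense set of directions. By continuity in $e$, for almost every $z$ its conclusion holds in all directions at once. At such a point, choose a unit vector $e$ orthogonal to all $\xi_i(z)$ with $i\in I(z)$. Both $\nabla(F\circ\varphi)(z)$ and $\nabla(G\circ\varphi)(z)$ are orthogonal to $e$, so their determinant is zero. This contradicts (3) and completes the proof of Theorem A. ∎
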